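\documentclass[oneside,a4paper]{amsart}
\usepackage[a4paper,width=15cm,height=24cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\T}{\mathbb{T}^2}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\qj}{\mathbf{j}}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\newcommand{\bigskipp}{\bigskip\noindent}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Imm}{Im}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem{defi}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
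\newtheorem{rem}[thm]{Remark}
\newtheorem{fact}{Fact}

\title[Isothermic tori and Bonnet pairs of arbitrary shape]{Isothermic tori and Bonnet pairs of arbitrary shape from foldings of finite-gap curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}
\begin{minipage}{13cm}\small
\textbf{Abstract.} We prove that any two continuous maps from a torus to Euclidean 3-space can be uniformly approximated by a Bonnet pair, that is, by two non-congruent real analytic immersions with the same metric and the same mean curvature. Likewise, every continuous map of a torus is a uniform limit of isothermic tori. The proof carries the folding of planar and spherical curvature lines over to closed finite-gap space curves and treats the folding angle as a control.
\end{minipage}
\end{center}

\section{Introduction}
\noindent This paper is about the possible shapes of two non-congruent immersed tori $f^+,f^-:\T\to\R^3$ that have in common
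\begin{itemize}
\item[(1)] the induced metric and
\item[(2)] the mean curvature function.
\end{itemize}
Two such surfaces form a \emph{Bonnet pair}. They are closely tied to isothermic surfaces, the surfaces with conformal curvature line coordinates. Indeed, a simply connected Bonnet pair arises from an isothermic surface by one integration, as Kamberov, Pedit and Pinkall showed following Bianchi \cite{KPP}. For closed surfaces the difficulty lies in the periods.

Lawson and Tribuzy \cite{LT} proved that a closed surface of non-constant mean curvature has at most one Bonnet mate, and that a sphere has none. The existence of compact Bonnet pairs stayed open until Bobenko, Hoffmann and Sageman-Furnas \cite{BHS} found pairs of analytic tori. These come from isothermic tori with a family of planar curvature lines, and they are the only published examples that we know of. The known isothermic tori are also quite special. Besides tori of revolution and tori of constant mean curvature in space forms, the main examples have planar or spherical curvature lines \cite{Be,BHS2}. For discrete versions see \cite{CLO,HS}.

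\bigskipp One might therefore expect that properties (1) and (2) strongly restrict the shape of a torus. We show that, in the uniform topology, they do not restrict it at all. Our main result, Theorem~\ref{thm_bonnet}, states:
\begin{quote}
\emph{For any continuous maps $\phi^+,\phi^-:\T\to\R^3$ and any $\varepsilon>0$ there is a real analytic Bonnet pair $f^\pm:\T\to\R^3$ with $|f^+-\phi^+|<\varepsilon$ and $|f^--\phi^-|<\varepsilon$ everywhere.}
\end{quote}
For example, one surface of the pair may follow a given knotted torus while the other follows a round torus, or lies in an arbitrarily small ball. In Corollary~\ref{cor_iso} we also obtain that isothermic tori are dense among all continuous maps $\T\to\R^3$.

These statements resemble the theorem of Nash and Kuiper \cite{Ku,Na}. However, our surfaces are analytic, and they solve a determined system of differential equations. The main result seems to be new even if property (2) is dropped. The classical source of isometric closed surfaces is an infinitesimal bending, and it produces two surfaces close to one another (see \cite{GQRZ} and the references there). In the opposite direction, Rivi\`ere \cite{Ri} showed that limits of isothermic surfaces are weakly isothermic when the total curvature and the conformal class stay bounded.

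\bigskipp\textbf{Folding of planar and spherical curvature lines.} An isothermic surface is swept out by a curve $x\mapsto f(x)$ that moves with velocity $|f_x|\nu$, where $\nu$ is a parallel unit normal field of the curve. At each moment there is a circle of such fields. For a general closed curve this motion is ill-posed and destroys closedness. For certain planar curves, which go back to Darboux, the angle of $\nu$ may instead be chosen as an arbitrary function of time, and the curves stay closed \cite{BHS2}. This free function is what closes the Bonnet tori of \cite{BHS}. Hoffmann and Szewieczek \cite{HS} discretized the construction, extended it to spherical curvature lines, and named it \emph{lifted-folding}. Their paper is our starting point. As there, we first close one curve and then close the other direction by folding.

\bigskipp\textbf{Folding of finite-gap curves.} The same freedom is present whenever the polynomial Killing field of the curve has a scalar square, and then the curves need not be spherical. In the language of integrable systems this is an instance of the functional parameters that Krichever and Novikov found in solutions of higher rank \cite{KN}. We regard folding as a control system. It can steer the extended frame independently at any finite number of spectral values, while the curve itself hardly moves. This is analogous to the control of spin ensembles by Li and Khaneja \cite{LK}. A Darboux transformation then turns these frames into the Fourier coefficients of a new surface.

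\bigskipp The argument is divided into three parts.

In \textbf{Section~\ref{sect_fold}} we construct closed curves whose monodromy is trivial to high order at the spectral value zero. Proposition~\ref{prop_fold} shows that folding them gives isothermic cylinders, and Proposition~\ref{prop_steer} shows that the folding can be steered.

\textbf{Section~\ref{sect_darboux}} treats Darboux transforms of such a surface at complex resonance points close to zero. The closed curve is traversed many times. After rescaling, the transforms converge to an explicit rational expression in plane waves (Proposition~\ref{prop_limit}).

In \textbf{Section~\ref{sect_shape}} we prove that these expressions approximate every continuous map, and we deduce the main results.

\bigskipp\textbf{Technical framework.} We write $\T=\R^2/2\pi\Z^2$ and $\R^3=\Imm\HH$. The Lie algebra of the M\"obius group is
\[
\g=\Big\{\mat{A}{B}{C}{-\bar A}\ \Big|\ A\in\HH,\ B,C\in\Imm\HH\Big\}.
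\]
Quaternionic $2\times2$ matrices act on $\HH^2=\C^4$, and $\tr$ is the trace on $\C^4$. A matrix function of a real spectral parameter is continued to complex parameters inside $\operatorname{End}\C^4$. The Appendix describes this model and collects the facts from control theory that we use.

\section{Folding of closed finite-gap curves}\label{sect_fold}
\noindent The aim of this section is a large supply of isothermic tori that stay close to one fixed curve but have very different extended frames. We use the standard Lax pair of isothermic surfaces \cite{Bu,BHPP,CGS} and polynomial Killing fields as in \cite{FP}.

\subsection{Isothermic tori and their potentials}
\begin{defi}\label{def_iso}
An immersion $f$ into $\R^3$ is \emph{isothermic in the coordinates $(x,y)$} if
\begin{equation}\label{equ_conf}
f_x\perp f_y,\qquad |f_y|=\kappa(y)\,|f_x|
\end{equation}
for a function $\kappa$ of $y$ alone, and the one-form $df^*:=|f_x|^{-2}(f_x\,dx-f_y\,dy)$ is closed.
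\end{defi}
\noindent Closedness forces $f_{xy}$ to be tangential. Hence $(x,\int\kappa\,dy)$ are conformal curvature line coordinates. The Christoffel dual $f^*$ is again isothermic in the coordinates $(x,y)$. The \emph{retraction form} of $f$ is the closed $\g$-valued one-form
\begin{equation}\label{equ_eta}
\eta=\mat{f\,df^*}{-f\,df^*f}{df^*}{-df^*f}.
\end{equation}

\begin{defi}
An \emph{isothermic torus} is an analytic immersion $\T\to\R^3$ that is isothermic in some linear coordinates. A \emph{potential} is a map $\Theta:\T\to\g$ such that $d\Theta$ is the retraction form of an isothermic torus.
\end{defi}
\noindent The set of potentials is invariant under adding constants and under the action of $SL_2(\Z)$ on $\T$. It is also invariant under multiplication by positive numbers, which amounts to rescaling $x$.

A matrix function $Z(\lambda)$ is \emph{twisted} if its diagonal entries are even in $\lambda$ and its off-diagonal entries are odd. In this case
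\[
\tilde Z(t):=\diag(1,\lambda)\,Z(\lambda)\,\diag(1,\lambda)^{-1}
\]
is a function of $t=\lambda^2$. For an isothermic surface with $f(0,0)=0$, the \emph{extended frame} $T$ is the solution of
\begin{equation}\label{equ_lax}
dT=-\lambda\mat{0}{df}{df^*}{0}T,\qquad T(0,0)=I.
\end{equation}
It is twisted and entire in $\lambda$. A direct computation shows that
\begin{equation}\label{equ_E}
E:=\mat{1}{f}{0}{1}\tilde T\quad\text{satisfies}\quad dE=-t\,\eta E,\qquad E=I-t\,\Theta+O(t^2),
\end{equation}
where $d\Theta=\eta$. In particular, $f$ and $\Theta$ are determined by $T$ modulo $\lambda^4$.

\subsection{A family of closed curves}
We begin with the spectral curve. It is obtained by conformal mapping, in the spirit of \cite{MO}.

\begin{lem}\label{lem_P}
There is a monic real polynomial $P$ of degree $9$, positive on $[0,\infty)$, such that for
\[
\vartheta(t):=\int_0^t\frac{s^4\,ds}{2\sqrt{P(s)}}
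\]
the functions $\cos\vartheta$ and $\sin\vartheta/\sqrt P$ extend to entire functions of $t$.
\end{lem}
\begin{proof}
Take the closed half-plane $\Imm p\geq0$ together with $\infty$. For $k=-4,\dots,4$, fold the segment $[(2k-1)\pi,(2k+1)\pi]$ by identifying $p$ with $4k\pi-p$. For real $p$ with $|p|\geq9\pi$, identify $p$ with $-p$. The boundary becomes a star with nine finite edges and one infinite edge, and the quotient is a Riemann sphere.

Both $\cos p$ and $dp^2$ descend to this sphere. At the nine tips the cone angle is $\pi$, so $dp^2$ has simple poles there. At the centre the angle is $10\pi$, so $dp^2$ has a zero of order $8$. At infinity $p^{-2}$ is a local coordinate. Let $t$ be the global coordinate that vanishes at the centre and satisfies $t=p^2+O(1)$ at infinity. Then
\[
dp^2=\frac{t^8\,dt^2}{4P(t)}
\]
with $P$ monic of degree $9$ and $P(0)\neq0$. Moreover, $\cos p$ is entire in $t$.

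The symmetry $p\mapsto-\bar p$ acts as $t\mapsto\bar t$ and fixes the infinite edge pointwise. Hence $P$ is real and this edge is the ray $t\geq0$. On it we have $P>0$ and $\vartheta=p-9\pi$. Therefore $\cos\vartheta=-\cos p$ is entire. Finally, $\sin\vartheta/\sqrt P=-2t^{-4}(\cos\vartheta)'$ is holomorphic away from $0$, and it is clearly holomorphic near $0$.
\end{proof}

We fix this polynomial. Note that
\begin{equation}\label{equ_theta}
\vartheta(t)=c_0t^5+O(t^6)\ \text{ with } c_0>0,
\end{equation}
and that $\vartheta(\lambda^2)-\lambda$ extends from large positive $\lambda$ to a function holomorphic at $\lambda=\infty$.

Let $\PP$ be the real vector space of twisted polynomials $X=\sum_{k=0}^9X_k\lambda^k$ with $X_k\in\g$. We write $a=a(X):=X_9$ for the top coefficient and put
\[
\M:=\{X\in\PP\mid X^2=-P(\lambda^2)\,I\}.
\]
For $X\in\M$ we have $a^2=-I$, that is,
\[
a=\mat{0}{e}{-e^{-1}}{0}\quad\text{with }e\in\R^3\setminus\{0\}.
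\]
Consider the ordinary differential equations
\begin{equation}\label{equ_xflow}
\partial_xX=[X,\lambda a(X)],\qquad \partial_xS=-\lambda a(X)\,S,\qquad S(0)=I.
\end{equation}
The first one is a vector field on $\PP$. It preserves $\M$, because $X(x)=S(x)X(0)S(x)^{-1}$. A solution in $\M$ defines a space curve by $f_x=e$, $f(0)=0$. We call $X\in\M$ \emph{regular} if the solution with initial value $X$ exists for $0\leq x\leq1$. This is an open condition.

For a Laurent series $Y$ at $\lambda=\infty$ we write $Y=Y_++Y_-$. Here $Y_+$ collects the terms of positive degree and $Y_-$ those of degree at most $0$.

\begin{prop}\label{prop_closed}
If $X\in\M$ is regular, then the solution $X(x)$ with initial value $X$ has period $1$, and
\begin{equation}\label{equ_monodromy}
S(1)=\cos\vartheta(\lambda^2)\,I-\frac{\sin\vartheta(\lambda^2)}{\sqrt{P(\lambda^2)}}\,X .
\end{equation}
In particular, $S(1)=I+O(\lambda^{10})$ and the curve is closed.
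\end{prop}
\begin{proof}
For large $|\lambda|$ put $\hat X:=\lambda X/\sqrt{P(\lambda^2)}$, where $\sqrt{P(\lambda^2)}\sim\lambda^9$. Then $\hat X_+=\lambda a$, and so $\partial_xX=[\hat X_-,X]$. Let $w$ solve
\begin{equation}\label{equ_w}
\partial_xw=\hat X_-w,\qquad w(0)=I.
\end{equation}
It is holomorphic and invertible near $\lambda=\infty$, including at $\infty$. Differentiation in $x$ shows that
\[
X(x)=w(x)X(0)w(x)^{-1},\qquad S(x)=w(x)\exp\big(-x\hat X(0)\big).
\]
Let $\mu$ be the right side of \eqref{equ_monodromy}. By Lemma~\ref{lem_P}, both $\mu$ and $\mu^{-1}$ are entire. Near infinity $\mu=\exp(-\vartheta X/\sqrt P)$. Hence the entire function
\[
S(1)\mu^{-1}=w(1)\exp\big((\vartheta-\lambda)X/\sqrt P\big)
\]
is bounded. So it equals its value $I$ at $\lambda=0$. Since $\mu$ commutes with $X$, we also get $X(1)=X(0)$.
\end{proof}

\begin{lem}\label{lem_regular}
The set $\M$ contains a regular element.
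\end{lem}
\begin{proof}
We first work with complex $2\times2$ matrices. Factor $P(t)-P(0)=t\,Q_1(t)Q_2(t)$ with complex polynomials $Q_1,Q_2$ of degree $4$, and put
\[
N:=\mat{i\sqrt{P(0)}}{\lambda Q_1(\lambda^2)}{-\lambda Q_2(\lambda^2)}{-i\sqrt{P(0)}}.
\]
Then $N^2=-P(\lambda^2)I$. Define $\hat N$ as in the previous proof. On a large circle, the loop $\exp(-x\hat N)$ depends holomorphically on $x\in\C$ and equals $I$ for $x=0$. Hence, for $x$ outside a discrete subset of $\C$, it has a unique Birkhoff factorization
\[
\exp(-x\hat N)=w^{-1}S,\qquad S|_{\lambda=0}=I,
\]
which depends holomorphically on $x$ (see \cite[Chapter~8]{PS}, or apply the analytic Fredholm theorem to the associated Toeplitz operators). Here $S$ is holomorphic and invertible inside the circle, and $w$ is so outside, including at $\infty$. By uniqueness both factors are twisted.

Thus $N(x):=SNS^{-1}=wNw^{-1}$ is a twisted trace-free polynomial of degree $9$ with square $-P(\lambda^2)I$. From $S_xS^{-1}=w_xw^{-1}-\hat N(x)$ we obtain $S_xS^{-1}=-\hat N(x)_+$. So $N(x)$ solves the first equation of \eqref{equ_xflow}. We restrict it to a horizontal line that misses the discrete set.

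Now regard $\C$ as a subalgebra of $\HH$ and conjugate each coefficient by $\diag(1,\qj)$. This is a homomorphism of real algebras that maps trace-free complex matrices into $\g$. It yields a solution in $\M$ that exists for all real $x$.
\end{proof}

\subsection{Folding}
For $X\in\M$ let $\h_X$ be the Lie algebra of twisted Laurent series $Y=\sum_{k\leq d}Y_k\lambda^k$, $Y_k\in\g$, that satisfy
\[
[X,Y]=0,\qquad\tr(XY)=0.
\]
Because $X^2$ is scalar, this algebra is large. Indeed, with $P=P(\lambda^2)$, the formula
\begin{equation}\label{equ_pi}
\pi_X(B):=\frac12\Big(B-\frac{XBX}{P}\Big)+\frac{\tr(XB)}{4P}\,X
\end{equation}
defines a projection onto $\h_X$ that does not raise the degree.

The top coefficient of an element of $\h_X$ commutes with $a$ and is orthogonal to $a$ with respect to the trace. Solving these linear equations, we find that in odd and even degree it lies, respectively, in
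\[
\h^{\mathrm{odd}}_a=\Big\{b_n:=\mat{0}{n}{-n/|e|^2}{0}\ \Big|\ n\perp e\Big\},\qquad \h^{\mathrm{even}}_a=\R\diag(e,e).
\]
We have $[b_n,b_{n'}]=-|e|^{-2}\diag([n,n'],[n,n'])$ and $[\diag(e,e),b_n]=b_{[e,n]}$. Therefore
\begin{equation}\label{equ_generate}
[\h^{\mathrm{odd}}_a,\h^{\mathrm{odd}}_a]=\h^{\mathrm{even}}_a,\qquad[\h^{\mathrm{odd}}_a,\h^{\mathrm{even}}_a]=\h^{\mathrm{odd}}_a.
\end{equation}

\bigskipp\textbf{Construction 1.} A \emph{folding} is an analytic path $X(0,y)$ of regular elements of $\M$, together with an analytic, nowhere vanishing $b(y)\in\h^{\mathrm{odd}}_{a}$, such that $\partial_yX=[X,\lambda b]$. It determines a frame $T(x,y)$ as follows:
\begin{itemize}
\item solve $\partial_yT=-\lambda b\,T$ along $x=0$, with $T(0,0)=I$;
\item for each $y$, solve \eqref{equ_xflow} with initial value $X(0,y)$ to obtain $X(x,y)$ and $S(x,y)$;
\item put $T(x,y):=S(x,y)\,T(0,y)$.
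\end{itemize}
Writing $b=b_n$, the direction of $n$ in the normal plane of the curve is the folding angle.

\begin{prop}\label{prop_fold}
The frame $T$ of a folding is the extended frame of an analytic immersion $f$ that is isothermic in $(x,y)$. Moreover,
\begin{equation}\label{equ_xperiod}
T(x+1,y)=T(x,y)\,S(1,0),
\end{equation}
so that $f$ and $\Theta$ have period $1$ in $x$.
\end{prop}
\begin{proof}
Fix $y$ and let $w(x)$ be as in \eqref{equ_w}. Put $Y(x):=w(x)\,\pi_{X(0,y)}(\lambda b(y))\,w(x)^{-1}$. Then
\[
Y=\lambda b(x,y)+Y_0+O(\lambda^{-1})\in\h_{X(x,y)},
\]
where $b(x,y)\in\h_a^{\mathrm{odd}}$ is conjugate to $b(0,y)=b(y)$. Since $Y$ commutes with $\hat X$, we have $\partial_xY=[\hat X_-,Y]=[Y,\lambda a]$. The coefficient of $\lambda$ in this identity, and that of $\lambda^9$ in $[X,Y]=0$, give
\[
\partial_xb=[Y_0,a]=[X_8,b].
\]
So $\partial_xb$ is the top coefficient $\delta a$ of $\delta X:=[X,\lambda b]\in\PP$. Put also $\delta T:=-\lambda bT$. Using $[a,b]=0$ we obtain
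\[
\partial_x\delta X=[\delta X,\lambda a]+[X,\lambda\,\delta a],\qquad \partial_x\delta T=-\lambda a\,\delta T-\lambda\,\delta a\,T.
\]
The pair $(\partial_yX,\partial_yT)$ solves the same linear system and has the same value at $x=0$. Hence the two pairs agree, and
\[
dT=-\lambda(a\,dx+b\,dy)\,T.
\]
The coefficient of $\lambda$ shows that $a\,dx+b\,dy$ is exact. Write $b=b_n$. Then $df:=e\,dx+n\,dy$ and $|e|^{-2}(e\,dx-n\,dy)$ are closed, and $n\perp e$. The scalar matrix $b^2=|n|^2|e|^{-2}I$ is non-zero and independent of $x$. Thus $f$ satisfies Definition~\ref{def_iso}.

Finally, $X(0,y)=T(0,y)X(0,0)T(0,y)^{-1}$. By \eqref{equ_monodromy} this gives $S(1,y)T(0,y)=T(0,y)S(1,0)$, which proves \eqref{equ_xperiod}.
\end{proof}

\subsection{Steering the folding}
From now on we fix a regular element $X^0\in\M$. For a non-zero real polynomial $\m(\lambda)$ let $\A$ be the finite-dimensional algebra of quaternionic $2\times2$ matrix polynomials modulo $\m$. A frame $T$ defines an element of $\A$ through its jets at the roots of $\m$. We fix norms on $\PP$ and $\A$.

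\begin{prop}\label{prop_steer}
Let $Z\in\h_{X^0}$ be a polynomial with $Z(0)=0$, and let $\delta>0$. Then there is a $2\pi$-periodic folding with $X(0,0)=X^0$ such that
\[
T(0,2\pi)\equiv e^{-2\pi Z}\pmod\m
\]
and
\[
|X(0,y)-X^0|+|T(0,y)-e^{-yZ}|_\A<\delta\qquad\text{for }0\leq y\leq2\pi.
\]
\end{prop}
\begin{proof}
\emph{The control system.} Let $B_1,B_2$ be a basis of $\h^{\mathrm{odd}}_{a(X^0)}$. For $X\in\PP$ put
\[
b_i:=\tfrac12(B_i-aB_ia)+\tfrac14\tr(aB_i)\,a .
\]
Choose an open neighbourhood $\mathcal U$ of $X^0$ in $\PP$ on which $b_1,b_2$ are linearly independent and in which all elements of $\M$ are regular. On $\mathcal U\times\A$ consider the polynomial vector fields
\[
V_i(X,T):=\big([X,\lambda b_i]-\lambda^{10}[a,b_i],\ -\lambda b_iT\big),\qquad i=1,2.
\]
Their flows preserve $\M\times\A$. Indeed, the derivative of $D:=X^2+P(\lambda^2)I$ along $V_i$ is
\[
[D,\lambda b_i]-\lambda^{10}\big(X[a,b_i]+[a,b_i]X\big).
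\]
Here $2[a,b_i]=aB_i(a^2+I)-(a^2+I)B_ia$, and $a^2+I$ is the top coefficient of $D$. So $D$ solves a homogeneous linear equation along each flow line.

On $\M$ we have $\lambda b_i=\pi_X(\lambda B_i)_+$, and $b_1,b_2$ form a basis of $\h_a^{\mathrm{odd}}$. Hence every trajectory of $u_1(y)V_1+u_2(y)V_2$ starting at $(X^0,I)$, with an analytic and nowhere vanishing control $(u_1,u_2)$, is a folding.

\medskip\noindent\emph{The brackets.} Let $\N$ be any orbit of $V_1,V_2$ in $(\mathcal U\cap\M)\times\A$. By Fact~\ref{fact_orbit} it is an analytic manifold. By a \emph{section} we mean a family $Y\in\h_X$ of bounded degree whose coefficients are analytic functions on $\N$. To a section we assign
\[
V_Y:=\big([X,Y_+],-Y_+T\big)=\big([Y_-,X],-Y_+T\big).
\]
The fields $V_1$ and $V_2$ have this form. Suppose that $V_Y$ and $V_{Y'}$ are tangent to $\N$, and put
\[
\nabla_YY':=V_Y(Y')-[Y_-,Y'].
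\]
Differentiating $[X,Y']=0$ and $\tr(XY')=0$ along $V_Y$ shows that $\nabla_YY'$ is a section. Its degree is at most that of $Y'$. The section
\[
Y'':=[Y,Y']+\nabla_YY'-\nabla_{Y'}Y
\]
has positive part $V_Y(Y'_+)-V_{Y'}(Y_+)+[Y_+,Y'_+]$. This means that $[V_Y,V_{Y'}]=V_{Y''}$.

If $Y$ and $Y'$ have degrees at most $k\geq1$ and $k'\geq1$, then the coefficient of $\lambda^{k+k'}$ in $Y''$ is $[Y_k,Y'_{k'}]$. Hence a bracket of length $k$ in $V_1,V_2$ belongs to a section of degree at most $k$. By \eqref{equ_generate}, the $\lambda^k$-coefficients of these sections span $\h_a^{\mathrm{odd}}$ for odd $k$ and $\h_a^{\mathrm{even}}$ for even $k$. Since $V_Y=0$ when $\deg Y\leq0$, induction on the degree gives:
\begin{equation}\label{equ_tangent}
V_Y\text{ is tangent to }\N\text{ at }(X,T)\text{ for every }Y\in\h_X .
\end{equation}

\medskip\noindent\emph{Conclusion.} Take $Y=\pi_X(Z)$. After truncating its first component to degree $9$, the field $V_Y$ is an analytic vector field on all of $\mathcal U\times\A$. By \eqref{equ_tangent} it is tangent to every orbit in $(\mathcal U\cap\M)\times\A$. Since $\pi_{X^0}(Z)=Z=Z_+$, its integral curve through $(X^0,I)$ is
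\[
\gamma(y)=(X^0,e^{-yZ}).
\]
Near each time, $\gamma$ is therefore a continuous curve in the orbit through its current point. By connectedness it is a continuous curve in the orbit of $(X^0,I)$. The claim now follows from Fact~\ref{fact_approx}, applied to this orbit.
\end{proof}

\section{Darboux transforms at small resonances}\label{sect_darboux}
\noindent The surfaces of Proposition~\ref{prop_steer} have no interesting shape, but we control their frames. In this section a Darboux transformation converts that information into a potential.

\subsection{A formula for the transformed potential}
Let $\omega$ be the symplectic form on $\C^4$ described in the Appendix, and write $v^\flat:=\omega(v,\cdot)$. Let $f$ be isothermic, with $E$ and $\Theta$ as in \eqref{equ_E}.

Choose finitely many distinct points $t_\alpha$ in the upper half-plane, and holomorphic germs $v_\alpha(t)\in\C^4$ at these points. We complete these data by their \emph{conjugates}, namely the germs $v_\alpha(\bar t)\qj$ at the points $\bar t_\alpha$. From now on the indices $\alpha,\beta$ run over the completed data. For a real constant $c$ put
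\[
\psi_\alpha(t):=E(t)\,v_\alpha(t),\qquad\psi_\alpha:=\psi_\alpha(t_\alpha),
\]
and define a symmetric matrix $\Omega$ by
\begin{equation}\label{equ_Omega}
\Omega_{\alpha\beta}:=\frac{\omega(\psi_\alpha,\psi_\beta)}{t_\alpha-t_\beta}\quad(\alpha\neq\beta),\qquad
\Omega_{\alpha\alpha}:=c+\omega\big(\partial_t\psi_\alpha(t_\alpha),\psi_\alpha\big).
\end{equation}
Let $\Psi$ be the matrix with columns $\psi_\alpha$, and $\Psi^\flat$ the one with rows $\psi_\alpha^\flat$. With $\mathbf t:=\diag(t_\alpha)$ put $\Phi:=\Psi\mathbf t^{-1}$ and $\Phi^\flat:=\mathbf t^{-1}\Psi^\flat$.

The following is the usual iterated Darboux transformation (compare \cite{Bu}), written in the matrix form of \cite{Sa}. We include the short verification.

\begin{prop}\label{prop_darboux}
Suppose that $\Omega$ is invertible. Then
\[
R:=I+\Phi\,\Omega^{-1}\Psi^\flat
\]
takes values in the M\"obius group $Sp(1,1)$. If $\hat f:=R\cdot f$ avoids $\infty$, then $\hat f$ is isothermic in $(x,y)$, and its retraction form is the differential of
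\[
\hat\Theta:=\Theta+\Phi\,\Omega^{-1}\Phi^\flat\in\g.
\]
\end{prop}
\begin{proof}
From $dE=-t\eta E$ and \eqref{equ_Omega} we get
\[
d\Phi=-\eta\Psi,\qquad d\Phi^\flat=\Psi^\flat\eta,\qquad d\Omega=\Psi^\flat\eta\Psi,\qquad \mathbf t\Omega-\Omega\mathbf t=\Psi^\flat\Psi.
\]
The symplectic adjoint of $R$ is $I-\Psi\Omega^{-1}\Phi^\flat$. By the last identity it is the inverse of $R$. Hence $R\in Sp(4,\C)$. Since $\Omega$ is symmetric, $\hat\Theta\in\mathfrak{sp}(4,\C)$.

Right multiplication by $\qj$ permutes the $\psi_\alpha$ up to sign, and the formulas do not change when a germ changes sign. So $R$ and $\hat\Theta$ are quaternionic matrices.

Differentiation gives
\[
d\hat\Theta=(I+\Phi\Omega^{-1}\Psi^\flat)\,\eta\,(I-\Psi\Omega^{-1}\Phi^\flat)=R\eta R^{-1}.
\]
With $W:=\Psi\Omega^{-1}\Psi^\flat$ we have $RW=\Phi\Omega^{-1}\mathbf t\Psi^\flat$, and therefore $dR=R\,[W,\eta]$. The form $\eta$ annihilates the line $(f,1)^T\HH$ and has its image in this line. So $[W,\eta]$ preserves the line.

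Consequently, at each point $p$ the map $\hat f$ has the same 1-jet as the image of $f$ under the constant M\"obius transformation $R(p)$. By Fact~\ref{fact_moebius}, $\hat f$ is an immersion satisfying \eqref{equ_conf}, and its form \eqref{equ_eta} is $R\eta R^{-1}=d\hat\Theta$. In particular $d\hat f^*$ is closed.
\end{proof}

\subsection{The limit of long waves}
Let $f_0(x)$ be the closed curve determined by $X^0$. Let $E_0(x,t)$ and $\Theta_0(x)$ be given by \eqref{equ_E} along this curve. For $t$ near $0$ put
\[
J(t):=\tilde X^0(t)/\sqrt{P(t)},\qquad L_\pm(t):=\ker\big(J(t)\pm i\big),\qquad L_\pm:=L_\pm(0).
\]
Since $J\in\mathfrak{sp}(4,\C)$ and $J^2=-I$, the spaces $L_+(t)$ and $L_-(t)$ are complementary Lagrangian planes. By Proposition~\ref{prop_closed},
\begin{equation}\label{equ_floquet}
E_0(x,t)=\Pi(x,t)\exp\big(-x\vartheta(t)J(t)\big),\qquad\Pi(x+1,t)=\Pi(x,t),\qquad\Pi(x,0)=I,
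\end{equation}
where $\Pi$ is holomorphic near $t=0$.

\begin{defi}
A \emph{configuration} is a finite family $(\tau_\alpha,v_\alpha,m_\alpha,l_\alpha)$ of distinct points $\tau_\alpha$ in the upper half-plane, non-zero vectors $v_\alpha$, and integers $m_\alpha,l_\alpha$, such that for suitable signs $\epsilon_\alpha$
\[
v_\alpha\in L_{\epsilon_\alpha},\qquad\tau_\alpha^5=\epsilon_\alpha m_\alpha.
\]
We complete it by the conjugates $(\bar\tau_\alpha,v_\alpha\qj,-m_\alpha,-l_\alpha)$. For $(\xi,y)\in\T$ put
\[
\psi^0_\alpha:=v_\alpha\,e^{i(m_\alpha\xi+l_\alpha y)/2},\qquad
\Gamma_{\alpha\beta}:=\frac{\omega(\psi^0_\alpha,\psi^0_\beta)}{\tau_\alpha-\tau_\beta}\quad(\alpha\neq\beta),\qquad\Gamma_{\alpha\alpha}:=0,
\]
and
\begin{equation}\label{equ_Xi}
\Xi:=\sum_{\alpha,\beta}\frac{\big((I+\Gamma)^{-1}\big)_{\alpha\beta}}{\tau_\alpha\tau_\beta}\,\psi^0_\alpha\psi^{0\flat}_\beta,\qquad
R^0:=I+\sum_{\alpha,\beta}\frac{\big((I+\Gamma)^{-1}\big)_{\alpha\beta}}{\tau_\alpha}\,\psi^0_\alpha\psi^{0\flat}_\beta .
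\end{equation}
The configuration is \emph{small} if $I+\Gamma$ is invertible everywhere and no value of $R^0$ sends a point of the curve $f_0$ to $\infty$.
\end{defi}
\noindent The $\psi_\alpha^0$ are defined on $\T$ only up to sign, but $\Xi$ and $R^0$ do not depend on these signs. For fixed $\tau_\alpha$, a configuration is small whenever the vectors $v_\alpha$ are short enough.

\bigskipp\textbf{Construction 2.} Let a configuration, a large integer $n$ and $\delta>0$ be given. We traverse the curve $n$ times and put $\xi:=2\pi x/n$. Define $s>0$ by $nc_0s^5=\pi$.
\begin{itemize}
\item By \eqref{equ_theta}, $\vartheta=c_0\chi^5$ for a real local coordinate $\chi=t+O(t^2)$. Put $t_\alpha:=\chi^{-1}(s\tau_\alpha)$. Then
\begin{equation}\label{equ_resonance}
n\vartheta(t_\alpha)=\epsilon_\alpha\pi m_\alpha,\qquad t_\alpha/s\to\tau_\alpha\ \text{ as }n\to\infty.
\end{equation}
\item Let $v_\alpha(t):=\frac12\big(I+\epsilon_\alpha iJ(t)\big)v_\alpha\in L_{\epsilon_\alpha}(t)$.
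\item Choose a polynomial $Z\in\h_{X^0}$, divisible by $\lambda^4$, such that
\begin{equation}\label{equ_Z}
\tilde Z(t)\,v_\alpha(t)\equiv-\tfrac i2\,l_\alpha\,v_\alpha(t)\pmod{(t-t_\alpha)^2}.
\end{equation}
\item Apply Proposition~\ref{prop_steer} with $\m:=\lambda^4\prod(\lambda^2-t_\alpha)^2(\lambda^2-\bar t_\alpha)^2$. Let $f$ be the surface of the resulting folding.
\item Apply Proposition~\ref{prop_darboux} to $f$, with the germs $v_\alpha(t)$ and $c:=1/s$.
\end{itemize}
In this list $\alpha$ runs over the data in the upper half-plane.

A polynomial $Z$ as required exists. Near $t_\alpha$ choose a holomorphic trace-free endomorphism of $L_{\epsilon_\alpha}(t)$ that has $v_\alpha(t)$ as an eigenvector with eigenvalue $-il_\alpha/2$. Extend it by its negative transpose on the dual plane $L_{-\epsilon_\alpha}(t)$. The result $Z_\alpha(t)\in\mathfrak{sp}(4,\C)$ commutes with $\tilde X^0$, and $\tr(\tilde X^0Z_\alpha)=0$. By Hermite interpolation at $0$, $t_\alpha$ and $\bar t_\alpha$, there is a polynomial $B\in\g[t]$ with
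\[
B\equiv0\pmod{t^3},\qquad B\equiv Z_\alpha/P\pmod{(t-t_\alpha)^2}.
\]
By \eqref{equ_pi}, $\tilde Z:=P\,\pi_{\tilde X^0}(B)$ is a polynomial, and the corresponding twisted polynomial $Z$ has all required properties.

\begin{prop}\label{prop_limit}
For every small configuration, the map $\Xi$ is a uniform limit of potentials.
\end{prop}
\begin{proof}
We use Construction~2 and first check periodicity. It suffices to consider the data in the upper half-plane, since the conjugate data follow by symmetry.

By \eqref{equ_xperiod}, $f$ and $\Theta$ are periodic in $x$. The shift $x\mapsto x+n$ multiplies the germ $\psi_\alpha(t)$ by the scalar $\exp(i\epsilon_\alpha n\vartheta(t))$. By \eqref{equ_resonance}, this scalar equals $(-1)^{m_\alpha}$ at $t_\alpha$.

The folding is periodic, so $T(x,y+2\pi)=T(x,y)\,T(0,2\pi)$. Moreover $T(0,2\pi)\equiv e^{-2\pi Z}$ modulo $\m$. As $\lambda^4$ divides $Z$, both $f$ and $\Theta$ are periodic in $y$. By \eqref{equ_Z}, the shift $y\mapsto y+2\pi$ multiplies $\psi_\alpha(t)$ by $(-1)^{l_\alpha}$ modulo $(t-t_\alpha)^2$.

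Hence both shifts change the vectors $\psi_\alpha$ only by signs. Since $\omega$ is skew, they leave $\Omega_{\alpha\alpha}$ unchanged. So $R$, $\hat f$ and $\hat\Theta$ descend to $\T$ in the coordinates $(\xi,y)$, provided that $\Omega$ is invertible.

\medskip\noindent Now fix $n$ and let $\delta\to0$. By continuous dependence in \eqref{equ_xflow}, the frame $T(x,y)$ converges to $S(x,0)e^{-yZ}$ modulo $\m$, uniformly on $[0,n]\times[0,2\pi]$. Therefore $f\to f_0$ and $\Theta\to\Theta_0$. By \eqref{equ_floquet} and \eqref{equ_Z}, the 1-jet of $\psi_\alpha(t)$ at $t_\alpha$ converges to that of
\[
e^{i\epsilon_\alpha x\vartheta(t)+il_\alpha y/2}\ \Pi(x,t)\,v_\alpha(t).
\]
At $t_\alpha$ the exponential factor equals $e^{i(m_\alpha\xi+l_\alpha y)/2}$. Its derivative in $t$ does not contribute to $\Omega_{\alpha\alpha}$, again because $\omega$ is skew.

Consequently, if $\delta=\delta(n)$ is small enough, then as $n\to\infty$ we have uniformly
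\[
f\to f_0,\qquad\Theta=O(1),\qquad\psi_\alpha\to\psi^0_\alpha,\qquad\Omega_{\alpha\alpha}=1/s+O(1).
\]
With \eqref{equ_resonance} it follows that $s\Omega\to I+\Gamma$. Hence $\Omega$ is invertible for large $n$, and
\[
R=I+(s\Phi)(s\Omega)^{-1}\Psi^\flat\to R^0,\qquad s\hat\Theta=s\Theta+(s\Phi)(s\Omega)^{-1}(s\Phi^\flat)\to\Xi .
\]
Since the configuration is small, $\hat f$ avoids $\infty$ for large $n$. By Proposition~\ref{prop_darboux}, $\hat\Theta$ is then a potential, and so is $s\hat\Theta$.
\end{proof}

\section{Tori of prescribed shape}\label{sect_shape}
\noindent It remains to see which maps are approximated by the explicit expressions \eqref{equ_Xi}. This is a question of linear algebra.

\subsection{Prescribing Fourier coefficients}
Write $v\odot v':=vv'^\flat+v'v^\flat$. These products span $\mathfrak{sp}(4,\C)$, so that
\begin{equation}\label{equ_split}
\g\otimes\C=(L_+\odot L_+)\oplus(L_+\odot L_-)\oplus(L_-\odot L_-).
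\end{equation}
The two outer summands will come from single waves. The middle one will come from the beat of two waves with nearly equal high frequencies.

\begin{lem}\label{lem_fourier}
Let $\phi:\T\to\g$ be a trigonometric polynomial of the form
\[
\phi=\sum_{m>0}\big(\phi_m\,e^{i(m\xi+l_my)}+\text{conjugate}\big),\qquad\phi_m\in\g\otimes\C,\quad l_m\in\Z .
\]
For every $\varepsilon>0$ there are a small configuration and a number $\rho>0$ such that $|\rho^{-1}\Xi-\phi|<\varepsilon$.
\end{lem}
\begin{proof}
Put $e_\alpha:=e^{i(m_\alpha\xi+l_\alpha y)}$. Expanding $(I+\Gamma)^{-1}$ for fixed $\tau_\alpha$ gives $\Xi=\Xi_1+\Xi_2+O(\max|v_\alpha|^6)$, where
\[
\Xi_1=\sum_\alpha\frac{v_\alpha v_\alpha^\flat}{\tau_\alpha^2}\,e_\alpha,\qquad
\Xi_2=-\sum_{\{\alpha,\beta\}}\frac{\omega(v_\alpha,v_\beta)}{\tau_\alpha\tau_\beta(\tau_\alpha-\tau_\beta)}\ v_\alpha\odot v_\beta\ e_\alpha e_\beta .
\]
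The second sum runs over unordered pairs of distinct indices. The conjugate data contribute the conjugate terms. Split $\phi_m=\phi_m^++\phi_m^0+\phi_m^-$ according to \eqref{equ_split}.

\medskip\noindent\emph{Single waves.} Each of the two equations $\tau^5=\pm m$ has two roots in the upper half-plane. Every element of $L_\pm\odot L_\pm$ is a sum of at most two squares $vv^\flat$, because $\dim L_\pm=2$. So we can attach vectors in $L_\pm$ and the frequency $(m,l_m)$ to these roots in such a way that they contribute exactly $\phi_m^\pm e^{i(m\xi+l_my)}$ to $\Xi_1$. Zero vectors are omitted.

\medskip\noindent\emph{Beats.} Write each $\phi_m^0$ as a finite sum of terms $w\odot w'$ with $w\in L_+$, $w'\in L_-$ and $\omega(w,w')\neq0$. This is possible by using bases of $L_+$ and $L_-$ whose four pairings are all non-zero. Number all these terms, for all $m$, by $k=1,\dots,K$.

Let $M$ be a large integer and $\zeta:=e^{2\pi i/5}$. Suppose that the $k$-th term is $w\odot w'$ and belongs to $\phi_m^0$. For $\nu=1,2$ put
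\[
\tau_\nu:=(kM+m)^{1/5}\zeta^\nu,\qquad\tau'_\nu:=(kM)^{1/5}\zeta^\nu,
\]
and add to the configuration the four data
\[
\big(\tau_\nu,\ r_\nu\tau_\nu w,\ kM+m,\ l_m\big),\qquad\big(\tau'_\nu,\ r_\nu\tau'_\nu w',\ -kM,\ 0\big).
\]
Here $r_1=r$ and $r_2=ir$, with $r\in\C$ to be chosen. For large $M$ all points $\tau_\alpha$ of the configuration are distinct.

Since $r_1^2+r_2^2=0$, these four data contribute nothing to $\Xi_1$. The two pairs $\{\tau_\nu,\tau'_\nu\}$ contribute to $\Xi_2$ the term
\[
-\frac{r^4\,(\zeta+\zeta^2)\,\omega(w,w')}{(kM)^{-1/5}-(kM+m)^{-1/5}}\ \ w\odot w'\ e^{i(m\xi+l_my)}.
\]
We choose $r$ so that the numerical factor equals $1$. Then $|r|^4=O(M^{-6/5})$.

Consider any other pair among the beat data and their conjugates, apart from the pairs $\{\tau_\nu,\tau'_\nu\}$ and their conjugate pairs. Its two points have different arguments or belong to different $k$. Their distance is therefore at least a constant times $M^{1/5}$, while their moduli are $O(M^{1/5})$. So the pair contributes $O(M^{-6/5}M^{1/5})=O(M^{-1})$ to $\Xi_2$. The number of pairs does not depend on $M$. We fix $M$ so that these contributions add up to less than $\varepsilon/2$.

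\medskip\noindent\emph{Scaling.} Multiply the vectors of the single waves by $\rho^{1/2}$ and those of the beats by $\rho^{1/4}$. All terms computed so far are multiplied by $\rho$. The terms of $\Xi_2$ that involve a single wave are $O(\rho^{3/2})$, and so is the remainder of the expansion. Hence
\[
|\rho^{-1}\Xi-\phi|<\varepsilon/2+O(\rho^{1/2}).
\]
For small $\rho$ the configuration is small and the claim follows.
\end{proof}
\noindent The proof needs two roots of each equation $\tau^5=\pm m$ in the upper half-plane. This is why we asked for a zero of order five in \eqref{equ_theta}.

\begin{thm}\label{thm_potential}
Every continuous map $\T\to\g$ is a uniform limit of potentials of real analytic isothermic tori.
\end{thm}
\begin{proof}
It suffices to approximate a trigonometric polynomial. We may assume that its mean is zero, since constants can be added to potentials. For a large integer $N$, the map $(m,l)\mapsto m+Nl$ is injective and non-zero on its finite set of frequencies. After composing with an element of $SL_2(\Z)$, the polynomial therefore has the form required in Lemma~\ref{lem_fourier}. By Proposition~\ref{prop_limit}, the maps $\rho^{-1}\Xi$ of that lemma are uniform limits of potentials.
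\end{proof}

\subsection{Isothermic tori and Bonnet pairs}
The entries of a potential are themselves surfaces. The lower left entry gives:

\begin{cor}\label{cor_iso}
Every continuous map $\phi:\T\to\R^3$ is a uniform limit of real analytic isothermic immersions $\T\to\R^3$.
\end{cor}
\begin{proof}
Apply Theorem~\ref{thm_potential} to the map with lower left entry $\phi$ and all other entries zero. By \eqref{equ_eta}, the lower left entry of a potential is the Christoffel dual of an isothermic torus. It is thus itself an isothermic torus.
\end{proof}

For Bonnet pairs we use the following result of Kamberov, Pedit and Pinkall \cite{KPP}; see also \cite[Section~4.2]{BHS}. If $f$ is isothermic with Christoffel dual $f^*$, then the one-forms
\begin{equation}\label{equ_kpp}
df^\pm=(\pm1-f)\,df^*\,(\pm1+f)
\end{equation}
are closed. Their primitives are immersions with the same metric and the same mean curvature, and they are not related by an orientation preserving motion.

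\begin{thm}\label{thm_bonnet}
Let $\phi^+,\phi^-:\T\to\R^3$ be continuous and let $\varepsilon>0$. Then there are real analytic immersions $f^+,f^-:\T\to\R^3$ such that
\begin{itemize}
\item[(i)] $f^+$ and $f^-$ have the same metric and the same mean curvature function;
\item[(ii)] $f^+$ and $f^-$ are not related by an isometry of $\R^3$;
\item[(iii)] $|f^+-\phi^+|<\varepsilon$ and $|f^--\phi^-|<\varepsilon$ on $\T$.
\end{itemize}
\end{thm}
\begin{proof}
Consider the linear maps
\[
\ell^\pm:\g\to\R^3,\qquad\ell^\pm\mat{A}{B}{C}{-\bar A}:=B+C\mp(A-\bar A).
\]
The map $\phi:\T\to\g$ with entries $A=\frac14(\phi^--\phi^+)$, $B=0$ and $C=\frac12(\phi^++\phi^-)$ satisfies $\ell^\pm\phi=\phi^\pm$. By Theorem~\ref{thm_potential} there is a potential $\Theta$ so close to $\phi$ that the maps $f^\pm:=\ell^\pm\Theta$ satisfy (iii). They are analytic and defined on $\T$. By \eqref{equ_eta},
\[
df^\pm=df^*-f\,df^*f\mp(f\,df^*-df^*f),
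\]
which is \eqref{equ_kpp}. This proves (i), and it proves (ii) for orientation preserving isometries.

An orientation reversing isometry changes the sign of the mean curvature. If one related $f^+$ and $f^-$, then by (i) both would be closed minimal surfaces in $\R^3$, which is impossible.
\end{proof}

\begin{rem}
Uniform approximation in Theorem~\ref{thm_bonnet} cannot be replaced by $C^1$-approximation, because two $C^1$-limits of isometric surfaces induce the same metric. The surfaces that we construct are immersed tori. We make no claim about embedded surfaces, about higher genus, or about discrete nets.
\end{rem}

\appendix
\section{Quaternionic model and control theory}
\noindent We collect the conventions and the general facts used in the text.

\bigskipp The space $\HH^2$ is a right $\HH$-module with the Hermitian form $\langle u,v\rangle=\bar u_1v_2+\bar u_2v_1$. Its null lines are $(p,1)^T\HH$, $p\in\R^3$, and $\infty=(1,0)^T\HH$. The isometry group $Sp(1,1)$ has Lie algebra $\g$ and acts on the null lines by M\"obius transformations.

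Right multiplication by $\C\subset\HH$ turns $\HH^2$ into $\C^4$. Write $\langle u,v\rangle=h(u,v)+\qj\,\omega(u,v)$ with $h,\omega\in\C$. Then $\omega$ is a complex symplectic form, and $\omega(u\qj,v\qj)=\overline{\omega(u,v)}$. A complex endomorphism is a quaternionic matrix exactly when it commutes with $v\mapsto v\qj$. In this sense $Sp(1,1)$ and $\g$ are real forms of $Sp(4,\C)$ and $\mathfrak{sp}(4,\C)$, and the conjugate of $uv^\flat$ is $(u\qj)(v\qj)^\flat$. The symplectic adjoint of $uv^\flat$ is $-vu^\flat$. For $Z\in\mathfrak{sp}(4,\C)$ we have $(Zv)^\flat=-v^\flat Z$.

\begin{fact}\label{fact_moebius}
Condition \eqref{equ_conf} and the matrix \eqref{equ_eta} depend only on the 1-jet of $f$. If this 1-jet is moved by $R\in Sp(1,1)$ to a finite point, then \eqref{equ_conf} is preserved with the same $\kappa$, and $\eta$ becomes $R\eta R^{-1}$.
\end{fact}
\noindent This is immediate for similarities. For the inversion $f\mapsto f^{-1}$ it follows from the formula $df^*=-f_x^{-1}dx+\kappa^2f_y^{-1}dy$, which shows that $df^*$ becomes $-f\,df^*f$.

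\begin{fact}[Nagano \cite{Ng}]\label{fact_orbit}
Each orbit of a family of analytic vector fields on an analytic manifold is a connected immersed analytic submanifold. Its tangent spaces are spanned by the fields and their iterated Lie brackets.
\end{fact}

\noindent The last fact is a variant of the Chow--Rashevskii theorem. For that theorem and for the basic properties of the endpoint map we refer to \cite[Chapters~3 and~8]{ABB}.

\begin{fact}\label{fact_approx}
Let $V_1,V_2$ be analytic vector fields on a manifold $\N$ which, together with their iterated brackets, span every tangent space. Then every continuous curve $\gamma:[0,2\pi]\to\N$ is a uniform limit of trajectories of $u_1(y)V_1+u_2(y)V_2$ that have the same endpoints as $\gamma$, where $u=(u_1,u_2)$ is a nowhere vanishing trigonometric polynomial.
\end{fact}
\begin{proof}
Cut $\gamma$ into short arcs and apply the Chow--Rashevskii theorem in a small connected neighbourhood of each arc. After rescaling time, we obtain a piecewise constant control $u^0$, with non-zero values, whose trajectory is close to $\gamma$ and has the same endpoints.

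The proof of that theorem also gives arbitrarily small non-zero times $s_1,\dots,s_d$, where $d=\dim\N$, at which some composition of flows
\[
(s_1,\dots,s_d)\mapsto e^{s_dV_{i_d}}\circ\dots\circ e^{s_1V_{i_1}}\big(\gamma(0)\big)
\]
has full rank. We insert this short path, followed by its reverse, at the beginning of the trajectory. Then the endpoint map, which is continuously differentiable near $u^0$ in $L^2([0,2\pi],\R^2)$, is a submersion at $u^0$.

By density, its differential is bijective on some $d$-dimensional space $\mathcal W$ of trigonometric polynomials. By the implicit function theorem, every control $u$ near $u^0$ can be corrected by some $w(u)\in\mathcal W$ so that its trajectory ends at $\gamma(2\pi)$, and $w(u)\to0$ as $u\to u^0$.

Let $|u^0|\geq2c>0$. The set $\{|u|\geq2c\}\subset\R^2$ is connected, so $u^0$ is an $L^2$-limit of continuous periodic controls with values in it. Hence $u^0$ is an $L^2$-limit of trigonometric polynomials $u$ with $|u|\geq c$. Eventually the corrected controls $u+w(u)$ vanish nowhere, and their trajectories converge uniformly to that of $u^0$.
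\end{proof}

\end{document}
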